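# Fundamental Limits of Secure Caching, Private Retrieval and Exact Repair without Linearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Converses for caching and distributed storage are often tight only when data is stored uncoded or the code is linear. This paper removes those assumptions when the pieces used for decoding are functions of individual stored blocks. Each block is given a conditionally independent copy of what the rest of the system knows about it. Three results follow.

- The principal one determines the storage–bandwidth tradeoff of $(n,k,d)$ exact-repair codes with $k=d$, for all $n$ and $d$ and for arbitrary codes.
- Private retrieval from $N$ files at download cost $D$ requires storage $ND/(D-1)-O(\log N)$, so MDS storage is asymptotically optimal among all storage codes.
- For caching with secure delivery to many users, the Sengupta–Tandon–Clancy rate is optimal up to an additive logarithm among all block placements, including in the small-buffer regime.

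Caching with unrestricted placement is not settled here.

## I. Introduction

Maddah-Ali and Niesen [1] showed that a server can reduce its peak load by designing the users' caches together with a coded multicast. Their tradeoff is now known to be optimal to within a factor of about two [2].

Sengupta, Tandon and Clancy [3] required in addition that a wiretapper learn nothing from the multicast. With $N$ files, caches of size $M$ and many users, their rate approaches $(N-M)/(M-1)$. Their scheme is optimal under uncoded placement when there are at least as many files as users [4]. Yan and Tuninetti [5] reduced the general gap from $17$ to $8$, again excluding small caches with more users than files. That regime is listed as an open problem in [3].

Once the multicast is known, the server's data forms a code whose redundancy is at most the rate, and each user recovers a file from pieces of that code. A converse must show that such recovery forces redundancy. The same question underlies two open problems in distributed storage.

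In *private information retrieval* (PIR) [6], the optimal download from separately MDS-coded files is known [7]. Coding across files can do better [8], as can nonlinear coding [9]. For arbitrary storage codes, the storage–download tradeoff has been approximated within a factor of two [10].

In *exact repair* [11], Tian determined the tradeoff of the $(4,3,3)$ and $(5,4,4)$ systems by computer-aided proofs [12]. For $k=d$, Prakash and Krishnan [13], Elyasi, Mohajer and Tandon [14], and Duursma [15] obtained a converse for *linear* codes. It is met by layered codes [16] and determinant codes [17]. The bounds for arbitrary codes, such as those in [15] and [18], are weaker. To our knowledge the tradeoff has been open for every $d\ge5$.

The main contribution of this paper is a pair of information inequalities, Theorems 2 and 5, valid for arbitrary random variables. The first gives the caching and retrieval results. The second proves that the linear exact-repair tradeoff for $k=d$ holds for all codes.

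Several ingredients are borrowed. Conditionally independent copies go back to Zhang and Yeung [19], and related auxiliary variables have replaced intersections of subspaces in secret sharing [20]. The iteration behind Theorem 5 follows the linear arguments of [13], [15]. The chain behind Theorem 2 imitates the Harder–Narasimhan filtration, and privacy enters as in [6]. The new step is to take a separate copy over each block and to account for the copies block by block.

## II. System Model

All random variables have finite alphabets. We write $[s]=\{1,\dots,s\}$ and $V_{>l}=(V_{l+1},V_{l+2},\dots)$, and define $V_{\ge l}$ likewise.

### A. Caching with secure delivery

A server holds $N\ge2$ independent uniform files $W=(W_1,\dots,W_N)$ of $F$ bits each, and an independent key. User $k\in[K]$ holds a cache $Z_k$ with $H(Z_k)\le MF$. For each demand vector, the server sends a message $X$ of $RF$ bits, produced by an arbitrary randomized encoder.

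As in [3], $(M,R)$ is *securely achievable* if, for every $\epsilon>0$ and all large $F$, some scheme has error probability at most $\epsilon$ and $I(X;W)\le\epsilon$ for every demand.

**Definition 1.** A placement is an *$(L,\kappa)$ block placement* if the following hold.

1. The key consists of at most $\kappa F$ uniform bits.
2. The file bits and key bits are partitioned into blocks $V_1,\dots,V_s$.
3. Each block has a list of functions $\phi_l(q,\cdot)$, $q\in[L]$, and $Z_k=\big(\phi_l(q_{k,l},V_l)\big)_{l\in[s]}$ for some indices $q_{k,l}$.

Let $R_s^{L,\kappa}(M,K)$ be the infimum of the rates securely achievable with such placements.

Blocks may have any size and may mix files and key. The functions may be nonlinear. Uncoded placement is the case of one-bit blocks with $L=2$.

### B. Private retrieval

Server $l\in[s]$ stores a function $V_l$ of the $N$ files. To obtain $W_n$, a user draws a query $Q^{[n]}=(Q_1^{[n]},\dots,Q_s^{[n]})$, independent of the files. It receives the answers $A^{[n]}=(A_1^{[n]},\dots,A_s^{[n]})$, where
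$$A_l^{[n]}=\phi_l(Q_l^{[n]},V_l).\tag{1}$$
The query and answers must determine $W_n$. The scheme is *private* if, for each $l$, the law of $Q_l^{[n]}$ does not depend on $n$. Its storage and download costs are at most $C$ and $D$ if
$$\sum_l H(V_l)\le CF,\qquad \sum_l H(A_l^{[n]}\mid Q_l^{[n]})\le DF.$$

### C. Exact repair

In an $(n,k,d)$ code, a uniform message of $B$ bits is stored on $n>d$ nodes, each of entropy at most $\alpha$. Any $k$ nodes determine the message. The content of any node can be recovered exactly from any $d$ others, each sending a function of its own content of entropy at most $\beta$. These functions may depend on the failed node and on the helper set.

The *tradeoff region* is the closure of the set of achievable pairs $(\bar\alpha,\bar\beta)=(\alpha/B,\beta/B)$.

### D. Copies

A *copy of $G$ over $P$* is a new variable $G'$, drawn from the conditional law of $G$ given $P$, independently of all existing variables given $P$. In particular, $(G',P)$ has the same law as $(G,P)$.

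## III. Caching with Secure Delivery and Private Retrieval

The first result bounds the secure rate when users far outnumber files.

**Theorem 1.** *Let $N\ge2$, $1<M<N$, $L\ge2$ and $\kappa>\frac{N-M}{M-1}$. Then*
$$\frac{N-M}{M-1}-\ln\frac{2(N-1)}{M-1}\;\le\;\liminf_{K\to\infty}R_s^{L,\kappa}(M,K)\;\le\;\limsup_{K\to\infty}R_s^{L,\kappa}(M,K)\;\le\;\frac{N-M}{M-1}.$$

The proof is given in Appendix A. The ratio of the two bounds tends to one as $(M-1)/(N-1)\to0$, uniformly in $N$. For block placements and many users, the scheme of [3] therefore has the correct leading constant in the small-buffer regime.

The lower bound comes from the following inequality.

**Theorem 2.** *Let $V=(V_1,\dots,V_s)$ and $Y$ be arbitrary random variables, and let $W=(W_1,\dots,W_N)$, $N\ge2$, be a function of $V$. Let $Q^{[n]}$, $n\in[N]$, be private queries independent of $(V,Y)$, with answers given by (1). Define*
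$$\rho=\sum_l H(V_l\mid Y,W_1)-H(V\mid Y,W_1),\qquad \omega=H(W\mid Y,W_1),$$
$$u=H(A^{[1]}\mid Q^{[1]},Y,W_1),\qquad \eta=\max_n H(W_n\mid A^{[n]},Q^{[n]},Y).$$
*Then, for every real $y\ge1$,*
$$\rho\;\ge\;\frac{(y-1-\ln y)\,\omega-y^2u/4}{N-1}-y\eta.\tag{2}$$

Appendix B contains the proof. Applied to private retrieval, the inequality gives the following.

**Theorem 3.** *For any number of servers and $1<D\le2N-1$, every private retrieval scheme with costs at most $C$ and $D$ satisfies*
$$C\;\ge\;\frac{(N-1)D}{D-1}-1-\ln\frac{2(N-1)}{D-1}.\tag{3}$$
*For fixed $D>1$, the infimum of $C/N$ over all schemes and all numbers of servers tends to $D/(D-1)$ as $N\to\infty$.*

The proof is in Appendix C. Storage with an $[s,j]$ MDS code has $C=Ns/j$ and $D\le s/(s-j)$ [7]. It meets (3) to within $O(\log N)$ for every fixed $1\le j<s$. Coding across files and nonlinear coding thus give no first-order gain over these points.

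### A. Intuition behind Theorem 1

Split the users into $N$ large groups, with group $n$ requesting $W_n$. A random member of group $n$ acts as a query for $W_n$, and its cache is the list of answers.

Each block has only $L$ possible answers, so it sees nearly the same statistics in every group. The queries are therefore nearly private. The blocks are independent before the multicast, so their redundancy after it is at most $RF$.

### B. Intuition behind Theorem 2

Let $T(y)$ be side information minimizing $I(T;V)+yH(A\mid T)$, built up as the price $y$ increases. Informally, $H(V)\approx\int H(A\mid T(y))\,dy$.

No further variable can predict the answers at a better price. This applies in particular to a copy, over the single block $V_l$, of the next piece of side information. That copy predicts $A_l$ exactly as well as the original does, which gives $H(V_l)\gtrsim\int H(A_l\mid T(y))\,dy$.

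The redundancy is thus at least the integral of $\sum_lH(A_l\mid T)-H(A\mid T)$. By privacy, this difference is at least roughly the remaining uncertainty of one file.

## IV. Exact Repair

We now state the principal result.

**Theorem 4.** *For all $n>d\ge1$, the tradeoff region of $(n,d,d)$ exact-repair codes is the set of pairs with $d\bar\alpha\ge1$ and*
$$r(r-1)(d+1)\,\bar\alpha+d(d+1)\,\bar\beta\;\ge\;r(r+1),\qquad r=1,\dots,d.\tag{4}$$
*Its corner points are*
$$(\bar\alpha_m,\bar\beta_m)=\Big(\frac{m+1}{m(d+1)},\;\frac{m+1}{d(d+1)}\Big),\qquad m=1,\dots,d.\tag{5}$$
*In particular, linear codes are optimal.*

The proof is given in Appendix D. The converse rests on the second inequality, proved in Appendix E.

**Theorem 5.** *Let $V_1,\dots,V_n$ be arbitrary random variables, and let $S_{l\to j}$ be a function of $V_l$ for $1\le l<j\le n$. Put*
$$B=H(V_1,\dots,V_n),\qquad \rho=\sum_lH(V_l)-B,\qquad e=\sum_jH(V_j\mid V_{>j},S_{1\to j},\dots,S_{j-1\to j}).$$
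*Then, for every integer $r\ge1$,*
$$\sum_{l<j}H(S_{l\to j})\;\ge\;r(B-e)-\binom r2\rho.\tag{6}$$

Because of the term $e$, the converse in Theorem 4 also holds when recovery is allowed a vanishing error probability.

**Example 1.** For $d=3$ and $d=4$, Theorem 4 recovers the regions of [12]. For $d=5$, the region is
$$15\bar\beta\ge1,\quad 2\bar\alpha+5\bar\beta\ge1,\quad 6\bar\alpha+5\bar\beta\ge2,\quad 36\bar\alpha+15\bar\beta\ge10,\quad 4\bar\alpha+\bar\beta\ge1,\quad 5\bar\alpha\ge1.\qquad\Diamond$$

### A. Intuition behind Theorem 5

In a linear code, the part of $V_l$ determined by the later nodes is the subspace $V_l\cap(V_{l+1}+\dots+V_n)$. The linear proofs reveal these subspaces and then repeat the argument on the resulting shortened code.

A nonlinear code need not have such a common part. A copy of $V_{>l}$ over $V_l$ has the two properties that matter:

- it reveals as much about each function of $V_l$ as the later nodes do;
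- it reveals only $I(V_l;V_{>l})$ bits about the whole system.

To iterate, we condition each node and its outgoing data on *that node's* copies only, and condition the message on *all* copies.

**Example 2.** Let $V_1,\dots,V_n$ be uniform bits subject to one parity check, with $S_{l\to j}=V_l$. Then $B=n-1$, $\rho=1$ and $e=0$. The first round of copies reveals $V_1$ and nothing else, the second reveals $V_2$, and so on. Equality holds in (6) for $r=n-1$ and $r=n$. $\Diamond$

**Remark 1** (*A caching converse for one demand*). Suppose user $j\in[K]$ requests $W_j$ and caches nothing about it. Suppose it holds an arbitrary function, of entropy at most $tF/(K-1)$, of each other requested file, where $t\in[K-1]$. Apply (6) with $r=t$ for each value of the multicast $X$, and average. For zero-error decoding this gives $R\ge K/(t+1)$, which is the coded multicast gain of [1] for a single demand and nonlinear caches. $\Diamond$

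## V. Discussion and Open Problems

- *Unrestricted placement:* Every placement is a block placement with one block and $L=K$, given a large enough key. Theorem 1 needs $L$ and $\kappa$ to stay fixed as $K$ grows. It therefore does not determine the unrestricted tradeoff of [3].
- *The logarithmic terms:* These arise from changing the reference file along the chain in Appendix B. We do not know whether they can be removed.
- *Finitely many servers:* For fixed $s$, Theorem 3 is asymptotically tight at the MDS points. The tradeoff between those points is not determined here.
- *Repair with $k<d$:* The bounds (4) remain valid, since their proof does not use $k=d$, but they are not tight in general.

## VI. Conclusion

We have shown that copies taken over individual blocks can replace subspace intersections in converses for stored data. This determines the exact-repair tradeoff for $k=d$ and the first-order storage cost of private retrieval, both for arbitrary codes. It also gives the leading constant of the secure caching rate under block placement.

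## Appendix A: Proof of Theorem 1

Put $\mu=(M-1)/(N-1)$, so that $(N-M)/(M-1)=1/\mu-1$.

**Achievability.** For integer $t$, Theorem 1 of [3] securely achieves
$$M=1+\frac{(N-1)t}{K},\qquad R=\frac{K-t}{t+1}.$$
That scheme uses $RF$ key bits, and each cache is a subset of the file and key bits. Take $t=\lfloor K\mu\rfloor$. Then $R\to1/\mu-1<\kappa$, which gives the upper bound.

**Choice of demand.** Let $p=\lfloor K/N\rfloor$ and consider $pN$ of the users. Let $\pi_l$ be the empirical law of $q_{k,l}$ over these users. Split them uniformly at random into $N$ groups of size $p$, and let $\pi_{l,n}$ be the empirical law in group $n$.

Each $\pi_{l,n}(q)$ has mean $\pi_l(q)$ and variance at most $\pi_l(q)/p$. By Cauchy–Schwarz,
$$\mathbb E\|\pi_{l,n}-\pi_l\|_{\rm TV}\le\tfrac12\sqrt{L/p}.$$
Since $\sum_lH(V_l)\le(N+\kappa)F$, some split satisfies, for every $n$,
$$\sum_l\|\pi_{l,n}-\pi_l\|_{\rm TV}\,H(V_l)\le\gamma F,\qquad \gamma=\tfrac12N(N+\kappa)\sqrt{L/p}.\tag{7}$$
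Fix this split. Let group $n$ request $W_n$, give any remaining users arbitrary requests, and let $Y=X$ be the multicast.

**Private queries.** To form $Q^{[n]}$, draw a user $k$ uniformly from group $n$. For each $l$, draw $Q_l^{[n]}$ given $q_{k,l}$ from a maximal coupling of $\pi_{l,n}$ with $\pi_l$. Then $Q_l^{[n]}\sim\pi_l$ for every $n$, so the queries are private.

Let $V_E$ denote the blocks on which $Q_l^{[n]}\ne q_{k,l}$. Given $k$ and the query, each of $Z_k$ and $A^{[n]}$ is a function of the other together with $V_E$. By (7), the average of $H(V_E)$ is at most $\gamma F$. Given the query, $k$ is independent of $(V,X)$, so conditioning on $k$ changes neither $u$ nor $\eta$.

**The four quantities.** Let $\delta F$ bound both the leakage and Fano's term. We may take $\delta\to0$ as $\epsilon\to0$ and $F\to\infty$. For a user in group 1,
$$H(Z_k\mid X,W_1)=H(Z_k\mid X)+H(W_1\mid X,Z_k)-H(W_1\mid X)\le(M-1+2\delta)F.$$
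It follows that
$$u\le(M-1+2\delta+\gamma)F,\qquad \eta\le(\delta+\gamma)F,\qquad \omega\ge(N-1-\delta)F.$$
The blocks are disjoint sets of independent bits, so they remain independent given $W_1$. Hence
$$\rho\le\sum_lH(V_l\mid W_1)-H(V\mid W_1)+I(V;X\mid W_1)\le RF.$$
Apply (2) with $y=2/\mu$, noting that $y-1-\ln y\ge0$. Let $\delta\to0$ and then $K\to\infty$, so that $\gamma\to0$. The lower bound tends to
$$y-1-\ln y-\frac{y^2\mu}{4}=\frac1\mu-1-\ln\frac2\mu.\qquad\blacksquare$$

## Appendix B: Proof of Theorem 2

All auxiliary variables are generated independently of the queries. For such a variable $T$, define
$$g_n(T)=H(A^{[n]}\mid Q^{[n]},T),\qquad c_l(T)=H(A_l^{[n]}\mid Q_l^{[n]},T).$$
By privacy, $c_l(T)$ does not depend on $n$. By subadditivity,
$$\sum_lc_l(T)\ge g_n(T)\quad\text{for every }n.\tag{8}$$

**Step 1: The chain.** Fix an integer $J\ge1$, and put $\Delta=y/J$ and $y_i=i\Delta$. Start with $T_0=(Y,W_1)$ and $n_0=1$. For $i\ge1$, choose $(n_i,U_i)$ to minimize
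$$I(W_n,U;V\mid T_{i-1})+y_i\,g_n(T_{i-1},W_n,U)$$
over $n\in[N]$ and over finite variables $U$ generated from $(V,T_{i-1})$. Set $T_i=(T_{i-1},W_{n_i},U_i)$.

The minimum exists. For fixed $n$ and each value of $(T_{i-1},W_n)$, the part depending on $U$ is the average of a continuous function of the posterior law of $V$. Carathéodory's theorem and compactness then apply.

Write
$$u_i=g_{n_i}(T_i),\qquad c_i=\sum_lc_l(T_i),\qquad \omega_i=H(W\mid T_i),\qquad \tau_i=I(T_i;V\mid T_{i-1}).$$
Thus $u_0=u$, $\omega_0=\omega$, and $c_i\ge u_i$ by (8).

Comparing the minimizer with $n=n_{i-1}$ and constant $U$ gives
$$0\le\tau_i\le y_i(u_{i-1}-u_i).\tag{9}$$
Comparing it with its own extensions gives, for every $n$ and $U$,
$$I(W_n,U;V\mid T_i)\ge y_i\big[u_i-g_n(T_i,W_n,U)\big].\tag{10}$$
Inequality (10) also holds for $i=0$, since $y_0=0$. Taking $n=n_i$ and keeping only the $l$-th answer yields
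$$I(U;V\mid T_i)\ge y_i\,I(U;A^{[n_i]}\mid Q^{[n_i]},T_i)\ge y_i\big[c_l(T_i)-c_l(T_i,U)\big].\tag{11}$$

**Step 2: Copies over one block.** Let $U$ be a copy of $T_{i+1}$ over $(V_l,T_i)$. Then
$$I(U;V\mid T_i)=I(U;V_l\mid T_i)=I(T_{i+1};V_l\mid T_i).$$
The $l$-th answer depends only on $V_l$ and the query, so $c_l(T_i,U)=c_l(T_{i+1})$. Hence (11) gives
$$I(T_{i+1};V_l\mid T_i)\ge y_i\big[c_l(T_i)-c_l(T_{i+1})\big].$$
Sum over $l$ and over $0\le i<h$, using summation by parts:
$$\sum_lH(V_l\mid T_0)\ge\Delta\sum_{i=1}^hc_i-y_hc_h+\sum_lH(V_l\mid T_h).\tag{12}$$
Taking $U=V_l$ in (11) shows that $\sum_lH(V_l\mid T_h)\ge y_hc_h$. By (12), the series $\sum_ic_i$ therefore converges. Its terms are nonincreasing, so $y_hc_h\to0$.

In the other direction, (9) gives
$$H(V\mid T_0)=\sum_{i=1}^h\tau_i+H(V\mid T_h)\le\Delta\sum_{i=0}^{h-1}u_i+\sum_lH(V_l\mid T_h).\tag{13}$$
Subtract (13) from (12) and let $h\to\infty$. Since $c_i\ge u_i$, we may discard the terms with $i>J$, obtaining
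$$\rho\ge\Delta\sum_{i=1}^J(c_i-u_i)-\Delta u.\tag{14}$$

**Step 3: Decoding.** Fix $i\ge1$. As $T_i$ contains $W_1$, some $n$ has $w:=H(W_n\mid T_i)\ge\omega_i/(N-1)$. By (8), the definition of $\eta$, and (10) with constant $U$,
$$c_i\ge g_n(T_i)\ge w-\eta+g_n(T_i,W_n)\ge w-\eta+u_i-w/y_i.$$
Combining this with $c_i\ge u_i$ and $\omega_i\le\omega$ gives
$$c_i-u_i\ge\frac{\omega_i-\min\{1,1/y_i\}\,\omega}{N-1}-\eta.\tag{15}$$

**Step 4: Summation.** Since $W$ is a function of $V$, we have $\omega_i\ge\omega-\sum_{j\le i}\tau_j$. By (9) and $j(J+1-j)\le(J+1)^2/4$,
$$\Delta\sum_{i=1}^J\omega_i\ge y\omega-\Delta^2\sum_{j=1}^Jj(J+1-j)(u_{j-1}-u_j)\ge y\omega-\frac{(y+\Delta)^2}{4}\,u.$$
Also,
$$\Delta\sum_{i=1}^J\min\{1,1/y_i\}\le\int_0^y\min\{1,1/x\}\,dx=1+\ln y.$$
Substitute these two bounds and (15) into (14). Letting $J\to\infty$ gives (2). $\blacksquare$

## Appendix C: Proof of Theorem 3

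Take $Y$ constant. Every file can be retrieved, so $V$ and $W$ determine each other. Thus $\eta=0$ and $\omega=(N-1)F$. Moreover,
$$\rho\le(C-N+1)F,\qquad u=H(A^{[1]}\mid Q^{[1]})-F\le(D-1)F.$$
Substituting $y=2(N-1)/(D-1)\ge1$ into (2) gives (3).

For achievability, Banawan and Ulukus [7] show that $[s,j]$ MDS storage, which has $C=Ns/j$, admits download cost
$$1+\frac js+\dots+\Big(\frac js\Big)^{N-1}<\frac{s}{s-j}.$$
Choose $j/s\le1-1/D$ arbitrarily close to $1-1/D$. The download cost is then at most $D$, and $C/N$ is arbitrarily close to $D/(D-1)$. $\blacksquare$

## Appendix D: Proof of Theorem 4

**Converse.** Any $d$ nodes determine the message, so $d\alpha\ge B$.

Now consider nodes $1,\dots,d+1$. Let $S_{l\to j}$ be what node $l$ sends when node $j$ is repaired from the other $d$ of these nodes. For $l>j$ this data is a function of $V_{>j}$, so $e=0$ in Theorem 5. Inequality (6) becomes
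$$\binom{r+1}2H(V_1,\dots,V_{d+1})\le\binom r2\sum_lH(V_l)+\sum_{l<j}H(S_{l\to j})\le\binom r2(d+1)\alpha+\binom{d+1}2\beta.$$
Since $H(V_1,\dots,V_{d+1})\ge B$, this proves (4).

**Achievability.** For every $n>d$ and $m\in[d]$, Elyasi and Mohajer [17] construct a linear $(n,d,d)$ exact-repair code over a sufficiently large field with
$$(\alpha,\beta,B)=\left(\binom dm,\ \binom{d-1}{m-1},\ m\binom{d+1}{m+1}\right),$$
measured in field symbols. These are the points (5). Their convex combinations are achieved by space sharing.

At the $m$-th point, the left side of (4) exceeds the right side by $(r-m)(r-m-1)/m$. Inequality $r$ is therefore tight at $m=r-1$ and $m=r$.

Let $(\bar\alpha,\bar\beta)$ satisfy the stated inequalities. The case $r=1$ gives $\bar\beta\ge\bar\beta_1$, and there are two possibilities.

- If $\bar\beta_m\le\bar\beta\le\bar\beta_{m+1}$ for some $m<d$, the case $r=m+1$ shows that the pair dominates a point on the segment joining corners $m$ and $m+1$.
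- If $\bar\beta\ge\bar\beta_d$, the pair dominates corner $d$, because $\bar\alpha_d=1/d$.

In either case the pair is achievable. $\blacksquare$

## Appendix E: Proof of Theorem 5

Write $V=(V_1,\dots,V_n)$ and $S_{\to j}=(S_{1\to j},\dots,S_{j-1\to j})$. For any tuple $T=(T_1,\dots,T_n)$ jointly distributed with $V$, define
$$a(T)=\sum_lH(V_l\mid T_l),\qquad b(T)=\sum_{l<j}H(S_{l\to j}\mid T_l),\qquad B(T)=H(V\mid T).$$

**One round.** For $l=1,\dots,n$ in turn, let $T_l'$ be a copy of $(V_{>l},T)$ over $(V_l,T_l)$. Put $T_l^+=(T_l,T_l')$. For every function $f$, the definition of a copy gives
$$H(f(V_l)\mid T_l^+)=H(f(V_l)\mid V_{>l},T).\tag{16}$$
We prove three relations.

First, by (16) and the chain rule,
$$a(T^+)=\sum_lH(V_l\mid V_{>l},T)=B(T).\tag{17}$$

Second, given $(V,T)$ the copies are independent, and the law of $T_l'$ depends only on $(V_l,T_l)$. With $T'=(T_1',\dots,T_n')$,
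$$\begin{aligned}
B(T)-B(T^+)&=H(T'\mid T)-H(T'\mid V,T)\\
&\le\sum_l\big[H(T_l'\mid T_l)-H(T_l'\mid V_l,T_l)\big]\\
&=\sum_lI(T_l';V_l\mid T_l)=a(T)-a(T^+).
\end{aligned}\tag{18}$$

Third, fix $j$. For $l<j$, the tuple $V_{>l}$ determines $V_{\ge j}$ and $S_{l+1\to j},\dots,S_{j-1\to j}$. By (16) and the chain rule,
$$\begin{aligned}
\sum_{l<j}H(S_{l\to j}\mid T_l^+)&=\sum_{l<j}H(S_{l\to j}\mid V_{>l},T)\\
&\le H(S_{\to j}\mid V_{\ge j},T)\\
&=H(S_{\to j}\mid V_{>j},T)-I(V_j;S_{\to j}\mid V_{>j},T)\\
&\le\sum_{l<j}H(S_{l\to j}\mid T_l)-H(V_j\mid V_{>j},T)+H(V_j\mid V_{>j},S_{\to j}).
\end{aligned}$$
Summing over $j$ gives
$$b(T^+)\le b(T)-B(T)+e.\tag{19}$$

**Iteration.** Start from constant $T^{(0)}$ and put $T^{(m+1)}=(T^{(m)})^+$. Let $a_m,b_m,B_m$ be the values of the three functions at $T^{(m)}$. Then $B_0=B$, $a_0-B_0=\rho$, and $b_0$ is the left side of (6).

By (18), $a_m-B_m$ is nonincreasing, so it never exceeds $\rho$. Together with (17), this gives
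$$B_{m+1}\ge a_{m+1}-\rho=B_m-\rho,$$
and hence $B_m\ge B-m\rho$. Finally, (19) and $b_r\ge0$ yield
$$b_0\ge\sum_{m=0}^{r-1}(B_m-e)\ge r(B-e)-\binom r2\rho.\qquad\blacksquare$$
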